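\documentclass[10pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\bD}{\mathbf D}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ac}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Correlation functions of the Hodge hierarchy\\ and integral factorial ratios}
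\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bertola, Dubrovin and Yang expressed the correlation functions of any KdV tau-function by cyclic traces of a matrix resolvent, and asked whether this can be done for every hierarchy of topological or cohomological type. We determine all cohomological field theories of rank one for which it can. They correspond to the integral factorial ratios of height one, which form three series and 52 sporadic cases. If two-point kernels are allowed in place of resolvents, the series extend to two continuous families. For every other theory of rank one, the correlation functions satisfy no algebraic differential equation with constant coefficients.
\end{abstract}

{\small\noindent\textbf{Keywords.} Hodge hierarchy; tau-function; correlation function; matrix resolvent; factorial ratio.}

\tableofcontents

\section{Introduction and results}

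Let $\tau(t_0,t_1,\dots)$ be a tau-function of the KdV hierarchy, and write $\p_p=\p/\p t_p$ and $\nabla(z)=\sum_p(2p+1)!!\,z^{-2p-2}\p_p$. The Main Theorem of \cite{BDY} states that, for $n\ge2$,
\begin{equation}\label{bdy}
\nabla(z_1)\cdots\nabla(z_n)\log\tau=-\frac1n\sum_{r\in S_n}\frac{\Tr\bigl(\Theta(z_{r_1})\cdots\Theta(z_{r_n})\bigr)}{\prod_{j}(z_{r_j}^2-z_{r_{j+1}}^2)}-\delta_{n,2}\frac{z_1^2+z_2^2}{(z_1^2-z_2^2)^2}.
\end{equation}
Here $r_{n+1}=r_1$, and $\Theta$ is a $2\times2$ matrix series whose coefficients are differential polynomials in $w=\p_0^2\log\tau$. That paper ends by asking whether such a formula holds for all hierarchies of topological or cohomological type. The first test case it names is the intermediate long wave (ILW) hierarchy.

Analogues of \eqref{bdy} have since been found for the Drinfeld--Sokolov \cite{BDY2,DVY}, Toda and discrete KdV \cite{DY}, AKNS \cite{Fu} and bigraded Toda \cite{Big} hierarchies. Versions with a two-point kernel are known for KP \cite{Z} and BKP \cite{WY}. Each of these starts from a given Lax or fermionic description. Our goal is to decide when a formula exists, for all theories of rank one.

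A cohomological field theory of rank one, with a flat unit of norm one, is given by a \emph{Hodge class}
\[
\exp\Bigl(-\sum_{i\ge1}\frac{(2i)!}{B_{2i}}\,s_i\,\mathrm{ch}_{2i-1}(\mathbb E)\Bigr),\qquad s_i\in\C,
\]
where $\mathbb E$ is the Hodge bundle. Its hierarchy is the \emph{Hodge hierarchy} \cite{DLYZ}; see \cite{HI} for its universality among tau-symmetric deformations of KdV. We put $\Lambda(x)=\sum_j(-x)^jc_j(\mathbb E)$, which has $s_i=\frac{B_{2i}}{2i(2i-1)}x^{2i-1}$. The class $1$ gives KdV, and $\Lambda(x)$ gives ILW \cite{Bu}.

Let $\cA$ be the completion of $\C[w_0,w_1,\dots]$, $w_j=\p_0^jw$, with respect to the weights $\deg w_j=j+2$. The correlation functions $\p_{p_1}\cdots\p_{p_n}\log\tau$, $n\ge2$, of the Hodge hierarchy are elements of $\cA$ that do not depend on the tau-function (Lemma \ref{local}). Infinite linear combinations of the $\p_p$ make sense on them.

\begin{definition}
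The hierarchy has a \emph{kernel formula} if there are
\begin{itemize}
\item a field $\nabla(z)=\sum_pc_p(z)\p_p$, where the $c_p\in\C((z))$ are linearly independent and have bounded pole order,
\item a finite square matrix $\Theta(z,z')$ over $\cA[[z,z']][1/zz']$, a number $c$ and an integer $N\ne0$,
\end{itemize}
such that, for all $n\ge2$,
\begin{equation}\label{main}
\nabla(z_1)\cdots\nabla(z_n)\log\tau=-\frac cn\sum_{r\in S_n}\frac{\Tr\bigl(\Theta(z_{r_1},z_{r_2})\cdots\Theta(z_{r_n},z_{r_1})\bigr)}{\prod_j(z_{r_j}^N-z_{r_{j+1}}^N)}+\delta_{n,2}\,b(z_1,z_2),
\end{equation}
with $b$ independent of $w$. It is a \emph{resolvent formula} if $\Theta(z,z')=\Theta(z)$. After $z\mapsto1/z$, \eqref{bdy} is a resolvent formula.

The hierarchy satisfies an \emph{algebraic equation in $m$ variables} if the derivatives of $\log\tau$ of order $\ge2$ along some $m$ linearly independent fields $\sum_pc_{ip}\p_p$, $c_{ip}\in\C$, are algebraically dependent over $\C$. Any Hirota equation of finite order is an example.
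\end{definition}

We distinguish three types of Hodge classes:
\begin{itemize}
\item[(A)] $\Lambda(x_1)\Lambda(x_2)\Lambda(x_3)$, where $x_1x_2+x_2x_3+x_3x_1=0$;
\item[(B)] $\Lambda(x_1/2)\Lambda(-x_1)\Lambda(x_2/2)\Lambda(-x_2)\Lambda(x_3)$, under the same condition;
\item[(C)] $\prod_{i=1}^K\Lambda(x/a_i)\prod_{j=1}^{K+1}\Lambda(-x/b_j)$, where $x\in\C$, the $a_i,b_j$ are positive integers, $\sum a_i=\sum b_j$, and
\begin{equation}\label{ratio}
\frac{(a_1n)!\cdots(a_Kn)!}{(b_1n)!\cdots(b_{K+1}n)!}\in\Z\qquad\text{for all }n\ge0 .
\end{equation}
\end{itemize}
By Bober's theorem \cite{Bo}, the ratios \eqref{ratio} form three series and 52 sporadic cases. The series give the classes of types (A) and (B) with commensurable nonzero $x_i$.

\begin{theorem}[Main Theorem]\label{thm}
Fix a Hodge class.

\noindent Part I. The following are equivalent: (a) the hierarchy has a resolvent formula; (b) it satisfies an algebraic equation in two variables; (c) the class is of type (C).

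\noindent Part II. The following are equivalent: (a) the hierarchy has a kernel formula; (b) it satisfies an algebraic equation in some number of variables; (c) the class is of type (A), (B) or (C).
\end{theorem}

The implications (a)$\Rightarrow$(b) are proved in Sect.\,\ref{s3}, and (b)$\Rightarrow$(c) in Sect.\,\ref{s4}. The implications (c)$\Rightarrow$(a) are proved in Sect.\,\ref{s5}, together with the next result.

\begin{theorem}\label{tau}
After a linear substitution of times, every tau-function of the Hodge hierarchy is a KP tau-function for type (A), and a BKP tau-function for type (B). For type (C) with $x=1$, let $N$ be the order of the monodromy at $\zeta=0$ of the hypergeometric equation \eqref{hyp}, and let $J$ be the set of $j>0$ such that $e^{2\pi ij/N}$ is one of its eigenvalues. Then
\begin{equation}\label{Phi}
\Phi=\exp\Bigl(2N\sum_{i,j\in J}\frac{T_iT_j}{i+j}\Bigr)\,\tau(t),\qquad t_p=-2\sum_{j\in J}(j/N)^pT_j,
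\end{equation}
satisfies the Kac--Wakimoto equation \eqref{KW} of a simply laced Lie algebra $\mathfrak g$. The resolvent in \eqref{main} has size $\dim\mathfrak g$.
\end{theorem}

For example, Chebyshev's ratio $\frac{(30n)!\,n!}{(15n)!(10n)!(6n)!}$ gives the class $\Lambda(\frac1{30})\Lambda(1)\Lambda(-\frac1{15})\Lambda(-\frac1{10})\Lambda(-\frac16)$. Here $N=30$, the set $J$ consists of the integers prime to $30$, and $\mathfrak g=E_8$.

A finite product $\prod\Lambda(x_i)$ determines its factors up to the relations $\Lambda(x)\Lambda(-x)=\Lambda(0)=1$. It is trivial if $s_i=0$ for all large $i$. Hence we obtain

\begin{corollary}
The ILW hierarchy has a kernel formula but no resolvent formula. A class of type (A) with $x_1x_2x_3\neq0$ has a resolvent formula if and only if $x_1/x_2\in\mathbb Q$. For $x\ne0$, the hierarchies of $\Lambda(x)^2$ and of $e^{x\,c_1(\mathbb E)}$ satisfy no algebraic equation.
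\end{corollary}

In particular, the question of \cite{BDY} has a negative answer.

\begin{remark}
KP integrability for type (A) is due to Kazarian \cite{Kaz} in the ILW case and to Alexandrov \cite{Al} in general. Alexandrov also showed that type (A) consists of the only Givental operators of rank one that can be identified with Heisenberg--Virasoro symmetries of KP. Part II excludes all equations, whatever their origin. The degenerate class $\Lambda(x/2)\Lambda(-x)$ of type (B) occurs, with BKP, in spin Hurwitz theory \cite{GKLS}. For the ratio $\binom{2n}n$, \eqref{Phi} is the known relation with KdV \cite{Al3,YZ}, and a substitution of the same shape occurs in the Hodge--FVH correspondence \cite{LYZZ}. As far as we know, the classification, the general class of type (B) and the sporadic classes are new.
\end{remark}

\paragraph{Organization of the paper.} Sect.\,\ref{s2} describes the solitons of the Hodge hierarchy. In Sect.\,\ref{s3} we show that an algebraic equation forces their phase factor to be rational in a suitable sense. Such phase factors are classified in Sect.\,\ref{s4}. The formulas are constructed in Sect.\,\ref{s5}, and Sect.\,\ref{s6} contains further remarks.

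\section{The Hodge hierarchy and its solitons}\label{s2}

Put $R(u)=\exp\sum_is_iu^{2i-1}=\sum_jR_ju^j$ and
\[
U=\exp\sum_{i\ge1}s_i\Bigl(\sum_{p\ge0}t_p\p_{p+2i-1}-\frac12\sum_{p=0}^{2i-2}(-1)^p\p_p\p_{2i-2-p}\Bigr).
\]
We set the dispersion parameter to $1$. By the Faber--Pandharipande equations, the partition function of the Hodge class is $U$ applied to a translate of the Witten--Kontsevich tau-function; see \cite[Sect.\,1]{DLYZ}. The next lemma is known \cite{BPS,DLYZ}. We include a proof of the form that we need.

\begin{lemma}\label{local}
Treat $s_i$ as a variable of weight $2-4i$. There are series $\Omega_{p_1\dots p_n}\in\C[w_0,w_1,\dots][[s]]$, $n\ge2$, homogeneous of weight $\sum(2p_i+1)$, such that $\p_{p_1}\cdots\p_{p_n}\log\tau=\Omega_{p_1\dots p_n}$ whenever $\tau=U\tau_0$ and $\tau_0$ is a KdV tau-function.
\end{lemma}
\begin{proof}
Up to a constant factor, $\tau_0$ is freely and polynomially parametrized by the numbers $\p_p\log\tau_0(0)$ and $\p_0^{j+2}\log\tau_0(0)$. The same numbers for $\tau$ differ from these by $O(s)$, so they are also coordinates. Conjugation by $U$ preserves the span of $1,t_p,\p_p$. Hence the family of all $\tau$ is stable under multiplication by exponentials of linear forms and under formal translations. The first property shows that the higher logarithmic derivatives at $0$ do not depend on the $\p_p\log\tau(0)$. The second extends the resulting identities to all $t$. Homogeneity holds because $U$ has weight zero when $\p_p$ has weight $2p+1$.
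\end{proof}

By homogeneity we may give the $s_i$ complex values, and then $\Omega_{p_1\dots p_n}\in\cA$. Replacing $R(u)$ by $R(xu)$, $x\neq0$, only rescales the variables.

Let $\la=k^2/2$ and $D=d/d\la$. Let $\bD$ be the sum of the operators $D$ in two variables $k,k'$. Define
\begin{gather}
\vp(k)=\sum_{j\ge0}\frac{R_j\,k^{2j-1}}{(2j-1)!!},\qquad \theta_p(k)=2\sum_{j\ge0}\frac{R_j\,k^{2p+2j+1}}{(2p+2j+1)!!},\notag\\
A(k,k')=\exp\Bigl(-2\sum_{p\ge0}(-D)^p\vp(k)\,\theta_p(k')\Bigr).\label{Adef}
\end{gather}
Since $D\theta_p=\theta_{p-1}$ and $D\theta_0=2\vp$, we have
\begin{equation}\label{Aeq}
\bD\log A=-4\vp(k)\vp(k'),\qquad A(k,-k')=A(k,k')^{-1}.
\end{equation}
A Laurent series in $k'$ killed by $\bD$ is even in $k'$, as one sees from its lowest odd term. Hence \eqref{Aeq} and $A(k,0)=1$ determine $A$.

The formal Laplace transform $\la^{j-1/2}/\Gamma(j+\frac12)\mapsto\nu^{-j-1/2}$ takes $\vp$ to
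\begin{equation}\label{lap}
I(\nu)=\sqrt{\pi/2\nu}\;R(1/\nu).
\end{equation}
For the class $\Lambda(x)$, $R(1/\nu)$ is the Stirling series of $\Gamma(\nu/x)$.

\begin{lemma}\label{sol}
The factor $A$ is symmetric, and equals $\bigl(\frac{k-k'}{k+k'}\bigr)^2$ times a unit of $\C[[k,k']]$. The series
\begin{equation}\label{soliton}
\tau=\sum_{S\subset\{1,\dots,M\}}\ \prod_{j\in S}a_j\,e^{\sum_p\theta_p(k_j)t_p}\prod_{i<j,\ i,j\in S}A(k_i,k_j)
\end{equation}
are tau-functions of the Hodge hierarchy. An element of $\cA$ that vanishes on all of them is zero.
\end{lemma}
\begin{proof}
For $R=1$, \eqref{soliton} is Hirota's KdV soliton, with frequencies $\ell_p(k)=2k^{2p+1}/(2p+1)!!$. Let $\sum V_{pq}u^pv^q=(1-R(u)R(v))/(u+v)$. For any sequence $\ell_p$,
\[
Ue^{\sum\ell_pt_p}=\exp\Bigl(\sum R_j\ell_{p+j}t_p+\tfrac12\sum V_{pq}\ell_p\ell_q\Bigr).
\]
So after a rescaling of the $a_j$, $U$ takes the KdV soliton to \eqref{soliton} with the factor
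\[
\Bigl(\frac{k-k'}{k+k'}\Bigr)^2\exp\sum V_{pq}\ell_p(k)\ell_q(k').
\]
Applying $\bD\log$ to the two terms of this product gives $-4/kk'$ and $4/kk'-4\vp(k)\vp(k')$. Thus the product is $A$.

On \eqref{soliton}, at $t=0$, we have $w_j=\sum_ia_i\theta_0(k_i)^{j+2}+O(a^2)$. Given a nonzero element of $\cA$, take its part of lowest degree in $w$, and then the part of lowest weight. This gives a nonzero polynomial in the sums $\sum_ia_i(2k_i)^{j+2}$, which does not vanish for large $M$.
\end{proof}

\section{From algebraic equations to the phase factor}\label{s3}

We use twice the fact that a nonzero countably generated $\C$-algebra has a homomorphism to $\C$. It allows us to specialize a countable system of identities over a larger field to $\C$, while keeping finitely many given elements nonzero.

\begin{proof}[Proof of (a)$\Rightarrow$(b)]
Let $\Theta$ have size $\rho$. Consider the series $F_S=\prod_{i\in S}\nabla(z_i)\log\tau$ for $S\subset\{1,\dots,m\}$, $|S|\ge3$. By \eqref{main} they are polynomials in $\rho^2m^2$ elements over $\Frac\C[[z_1,\dots,z_m]]$. For large $m$ they are therefore algebraically dependent over this field. The fields $\nabla(z_i)$ are linearly independent because the $c_p$ are. Specializing to $\C$ proves Part II.

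For a resolvent formula, any $\rho^2m+1$ of the $F_S$ are dependent. Take $m=2l$ with $(l-1)^2>2\rho^2l$. For each pair $2\le a,b\le l$ choose a set $S$ with $a$ elements $\le l$ and $b$ elements $>l$, and take a relation among these $F_S$. Identify $z_1,\dots,z_l$ one at a time, first dividing the coefficients of the relation by the largest possible power of the difference. Do the same with $z_{l+1},\dots,z_m$. The result is a nonzero relation among the $\nabla(z)^a\nabla(z')^b\log\tau$, which we specialize to $\C$.
\end{proof}

Now fix an algebraic equation in $m$ variables $y=(y_1,\dots,y_m)$. Its \emph{frequency vector} $f(k)$ has the components $\sum_pc_{ip}\theta_p(k)$, which are linearly independent odd series. The equation is satisfied by \eqref{soliton} with the exponents $f(k_j)\cdot y$. The use of soliton interactions as an obstruction to integrability goes back to \cite{ZS}.

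\begin{lemma}\label{dense}
The equation cannot be satisfied, for every $M$, by a series $1+\sum_{l\le M}b_le^{h_l\cdot y}+O(b^2)$ in which the $b_l$ are free variables and the $mM$ components of the $h_l$ are algebraically independent.
\end{lemma}
\begin{proof}
The lowest homogeneous part of the equation would vanish on the span of the jets of the $e^{h_l\cdot y}$. For large $M$ this span is the whole jet space.
\end{proof}

Let $\F=\C(\vp,D\vp,D^2\vp,\dots)$. By \eqref{Adef}, it is generated by the coefficients of any power of $A$, regarded as a series in $k'$.

\begin{proposition}\label{rat}
If the hierarchy satisfies an algebraic equation, then $\F$ is finitely generated and $A^n\in\Frac(\F\otimes_\C\F)$ for some $n\ge1$.
\end{proposition}
\begin{proof}
Suppose that for every number of solitons the $A_{ij}=A(k_i,k_j)$, $i<j$, are algebraically independent over the field generated by the $f(k_j)$. Then the equation holds for arbitrary values of the $A_{ij}$. Split the solitons into $M$ blocks of size $m$. In block $l$ put $a_j=b_l^{1/m}\epsilon^{m-1}$ and $A_{ij}=\epsilon^{-2}$, and between blocks put $A_{ij}=1$. As $\epsilon\to0$ we obtain $\prod_l(1+b_le^{h_l\cdot y})$, where $h_l$ is the sum of the $f(k_j)$ over block $l$. The Jacobian $\det(f_i'(k_j))$ of each block is nonzero, so this contradicts Lemma \ref{dense}.

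Hence some $A_{ij}$, say $A_{12}$, is algebraic over the field generated by the others and by the $f(k_j)$. Each of these generators lies in $\Bbbk((k_1))$ or in $\Bbbk((k_2))$, where $\Bbbk=\Frac\C[[k_3,k_4,\dots]]$. Specializing the coefficients to $\C$, we see that $A$ is algebraic over
\[
\mathcal L=\Frac\bigl(\C((k))\otimes\C((k'))\bigr).
\]
Let $A^e+\dots+a_0=0$ be its minimal equation. Since $\bD\log A\in\mathcal L$, differentiating gives $\bD\log a_0=e\,\bD\log A$. So $A^e/a_0$ is killed by $\bD$, and is even in $k'$. Therefore $A^{2e}=a_0(k,k')/a_0(k,-k')\in\mathcal L$. Put $n=2e$.

The coefficients of $A^n$ lie in a finitely generated subfield of $\C((k))$, so $\F$ is finitely generated. The fields $\C((k))$ and $\F((k'))$ are linearly disjoint over $\F$. Hence the first tensor factor of the numerator and denominator of $A^n$ can be taken in $\F$. By symmetry, so can the second.
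\end{proof}

\section{Classification of the phase factors}\label{s4}

In this section we assume the conclusion of Proposition \ref{rat}. Let $X$ be a smooth projective model of $\F$, and let $d=\dim X$. Thus $A^n$ is a rational function on $X\times X$.

We use the following terms. A \emph{copy} is the image $\chi$ of $\vp$ under a differential embedding of $\F$. We also regard it as a generic point of $X$. The algebraic closure of $\C(y,Dy,\dots)$ is denoted by $\ac y$, and $y$ has \emph{order one} if $\ac y$ has transcendence degree one. In that case $\C(y,Dy)$ is the function field of a curve, with a differential $d\la$ dual to $D$. Finally, $\cP$ is the field of complex Puiseux series in $k$, and $\sigma$ is the automorphism $k^q\mapsto e^{\pi iq}k^q$. We use $\sigma$ also for Puiseux series over larger constant fields $\cC$.

\subsection{Local structure and the bound $d\le2$}

For any $\chi$, let $A_\chi(k')$ be the series \eqref{Adef} with $\vp(k)$ replaced by $\chi$. Its logarithm is linear in $\chi$.

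\begin{lemma}\label{rep}
Let $\mathcal K\supset\C$ be a complete discretely valued field with valuation ring $\cO\supset\C$ and a continuous derivation $D$. Let $\chi\in\mathcal K$ be a copy. After a finite extension of $\mathcal K$,
\begin{equation}\label{dec}
\chi=\sum_im_i\vp(\kappa_i)+\psi,\qquad m_i\in\mathbb Q\setminus\{0\},\quad D\kappa_i=1/\kappa_i,\quad D^j\psi\in\cO\ \ (j\ge0).
\end{equation}
Here $\pm\kappa_i$ are the distinct zeros and poles of $A_\chi^n$ in the maximal ideal, and $2nm_i$ is the order at $\kappa_i$.
\end{lemma}
\begin{proof}
The series $A_\chi^n$ is a quotient of two elements of $\cO[[k']]$. By Weierstrass preparation and $A_\chi(-k')=A_\chi(k')^{-1}$, it equals $\prod_i\bigl(\frac{\kappa_i-k'}{\kappa_i+k'}\bigr)^{2nm_i}$ times a unit. The series $\bD\log A_\chi=-4\chi\vp(k')$ has no pole at $k'=\kappa_i$, so $D\kappa_i=1/\kappa_i$. By the chain rule, $A_{\vp(\kappa_i)}(k')=A(\kappa_i,k')$. Defining $\psi$ by \eqref{dec}, we see that $A_\psi^{2n}$ is a unit with constant term $1$. So $\log A_\psi\in\cO[[k']]$. As $\theta_p$ has order $2p+1$, this means that all $D^j\psi$ lie in $\cO$.
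\end{proof}

Two special cases will be used. If $D$ preserves the maximal ideal, there are no $\kappa_i$. In particular, \emph{a copy is bounded at the poles of $d\la$}. If $\chi$ is a Puiseux series over $\cC$, then $\kappa_i=\pm k$, and
\begin{equation}\label{pu}
\chi=m\vp+\psi,\qquad m\in\mathbb Q,\quad\psi\in\cC[[\la]].
\end{equation}

\begin{lemma}\label{trans}
Let $W$ be a prime component of the divisor of $A^n(\,\cdot\,,\vp)$ on $X_\cP$ that is not defined over $\C$. Then $W$ is defined over $\ac y$ for some $y\in\ac\vp$ of order one. Moreover, there is a copy \eqref{pu} with $m\ne0$ and of transcendence degree $d-1$ over $\cP$, for which $\ac\chi\cap\cP$ has transcendence degree one.
\end{lemma}
\begin{proof}
\emph{Step 1.} Write $\kappa$ for the variable $k$, and let $W$ be defined over $\C((\kappa^{1/e}))$. Its generic point $\chi_0$ embeds $\F$ into the function field of $W$. Choose a transcendence basis of this function field inside $\F$. Extend the $\kappa$-adic valuation so that the basis has independent residues, and let $\mathcal K$ be the completion. The residue fields of $\mathcal K$ and of $\F$ both have transcendence degree $d-1$. So the valuation is divisorial on $\F$, the field $\mathcal K$ is finite over the completion of $\F$, and $D$ extends continuously to $\mathcal K$. The series $A_{\chi_0}^n$ has a zero or a pole at $k'=\kappa$. Hence $\chi_0$ has the form \eqref{dec} with $\kappa_1=\kappa$.

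\emph{Step 2.} With $k$ a new variable, put
\[
\chi=\sum_im_i\,\vp\Bigl(\sqrt{k^2+\kappa_i^2-\kappa^2}\Bigr)+\sum_{j\ge0}D^j\psi\,\frac{(\la-\kappa^2/2)^j}{j!}.
\]
This is an element of a finite extension of $\Frac\cO[[\la]]$, on which we differentiate with respect to $\la$ only. Expanded at $\la=\kappa^2/2$, it becomes the Taylor series $\sum_jD^j\chi_0\,(\la-\kappa^2/2)^j/j!$ of $\chi_0$. Likewise, any $F(k)\in\C((k))$ becomes the Taylor series of $F(\kappa)$. Taking Taylor series is a differential embedding, so $\chi$ and $\chi_0$ satisfy the same differential equations over $\C((k))$.

Now expand $\chi$ at $k=0$. It takes the form \eqref{pu} with $m=m_1$ and $\cC=\overline{\mathcal K}$. It is a generic point over $\cP$ of a Galois conjugate of $W$, and we may assume that this conjugate is $W$.

\emph{Step 3.} Let $\chi'$ be the same series over a second field $\cC'\cong\cC$, linearly disjoint from $\cC$ over $\C$. Then $\cC((k))$ and $\cC'((k))$ are linearly disjoint over $\C((k))$. Indeed, a finite-dimensional subspace of $\cC((k))$ has a basis with $\C$-independent leading coefficients. So $\chi$ remains generic in $W$ over $\cP\ac{\chi'}$, and likewise over $\cP\ac{\sigma\chi'}$.

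The quotient of power series $H=A^n(\chi(k),\chi'(k'))$ satisfies $\bD\log H=-4n\chi(k)\chi'(k')$. Any irreducible factor of $H$ other than $k$ and $k'$ therefore defines a $\bD$-invariant curve. On such a curve $k^2=k'^2$. If $H$ were a monomial times a unit, $\bD\log H$ would have no term $1/kk'$. But this term has coefficient $-4nm^2\ne0$. So $H$ has a zero or a pole along $k'=k$ or along $k'=-k$.

It follows that $\chi$ is not generic in $X$ over $\ac{\chi''}$, where $\chi''$ is $\chi'$ or $\sigma\chi'$. Since $W$ has codimension one, it is defined over $\ac{\chi''}$, and hence over $\ac{\chi''}\cap\cP$. The copy $\chi''$ has transcendence degree $d$ over $\C$ and $d-1$ over $\cP$. So this differential field has transcendence degree at most one, and exactly one because $W$ is not defined over $\C$. As $W$ is also defined over $\ac\vp$, both assertions follow.
\end{proof}

We also need a simple dichotomy:
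\begin{equation}\label{dich}
\text{a Puiseux series $y$ of order one over $\cC$ lies in $\cP$ or in $\cC((\la))$.}
\end{equation}
Indeed, $y$ defines an arc on its curve. If the centre of the arc is a complex point, then $\la$ is a complex power series in a local parameter, and $y\in\cP$. Otherwise $d\la$ is regular and nonzero at the centre, so $\la$ is a local parameter.

\begin{proposition}\label{d2}
Either $d=1$, or $d=2$ and $\vp=g-\sigma g$, where $g\in\C((k))$ has order one.
\end{proposition}
\begin{proof}
Let $\F_1\subset\ac\vp$ be the algebraically closed field generated by the elements of order one. By Lemma \ref{trans}, the divisor of $A^n(\,\cdot\,,\vp)$ is defined over $\F_1$. So an automorphism of $\ac\vp$ over $\F_1$ multiplies this function by a constant. The expansion of the function at the point $\vp(k')$ is $1+O(k')$, and its coefficients generate $\F$. Hence the constant is $1$, and $\F_1=\ac\vp$.

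Take $\chi=m\vp+\psi$ from Lemma \ref{trans}, and put $\mathcal E=\ac\chi\cap\cP$. As $\ac\chi$ is generated by elements of order one, it contains such elements $y_2,\dots,y_d$ that are algebraically independent over $\cP$. By \eqref{dich} they are fixed by $\sigma$. Thus $\chi$ is algebraic over $\mathcal E(y_2,\dots,y_d)$, and $\sigma\chi$ is algebraic over $(\sigma\mathcal E)(y_2,\dots,y_d)$. In the identity $2m\vp=\chi-\sigma\chi$, specialize the $y_i$ to general complex numbers, keeping $\cP$ fixed. We get $\vp=g-g'$ with $g\in\mathcal E$ and $g'\in\sigma\mathcal E$. So $d\le2$.

If $d=2$, then $\mathcal E\cap\sigma\mathcal E=\C$. Since $\sigma^2\mathcal E=\mathcal E$ and $\sigma\vp=-\vp$, the element $g-\sigma g'=g'-\sigma g$ is a constant. Twice this constant is $g-\sigma^2g$, whose constant term is zero. Hence $g'=\sigma g$ and $g\in\C((k))$.
\end{proof}

\subsection{The case $d=1$}\label{d1}

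\begin{proposition}\label{typeC}
If $d=1$, the class is of type (C).
\end{proposition}
\begin{proof}
\emph{Step 1: a root system.} For copies $\chi,\chi'\in\cP$, let $(\chi,\chi')$ be $1/n$ times the order of $A^n(\chi,\,\cdot\,)$ at the point $\chi'$. This pairing is rational and symmetric, and $(\chi,\chi)=2$. For each $\chi$ it is nonzero for only finitely many $\chi'$. It is a residue of $d\log A_\chi$, so it extends to a bilinear form on the complex span of the copies.

In \eqref{pu} we have $2m=(\chi,\vp)$. Thus $\sigma\chi=\chi-(\chi,\vp)\vp$, and this is again a copy. Any copy $\chi'$ is carried to $\vp$ by a differential embedding $\ac{\chi'}\to\cP$. Hence the set of copies is stable under all the reflections $\chi\mapsto\chi-(\chi,\chi')\chi'$.

Join two copies by an edge if they are not orthogonal, and let $\Delta\subset\ac\vp$ be the connected component of $\vp$. If $\chi_0,\chi_1,\chi_2,\chi_3$ were a shortest path, then $\chi_1-(\chi_1,\chi_2)\chi_2$ would be adjacent to both $\chi_0$ and $\chi_3$. So $\Delta$ has diameter at most two, and it is finite. Let $V$ be its complex span, and let $r=\dim V$. The finite reflection group has no invariants in $V$, so the form is nondegenerate. Therefore $V$ is irreducible and $\Delta$ spans a rational structure on it.

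\emph{Step 2: the base curve.} Let $Y_0$ be the curve of the differential field generated by the coefficients of $\prod_{\chi\in\Delta}(T-\chi)$. For $\chi\in\Delta$, the map $\vp\mapsto\chi$ extends to a differential automorphism of $\ac\vp$. This automorphism preserves $\Delta$. So $\Delta$ is the set of branches of $\vp$ over $Y_0$.

At a point of $Y_0$ that is not a pole of $d\la$, expand these branches in Puiseux series. They form a connected component of the graph of copies. By \eqref{pu}, either they are all power series in $\la$, or this component is $\Delta$. In the second case the point is the centre $o$ of the original expansion. In both cases $\sigma$ permutes the branches, so the functions on $Y_0$ lie in $\C((\la))$.

Hence $d\la$ has no zeros on $Y_0$. Away from its poles, the local system $V$ is singular only at $o$, where the monodromy is a reflection. There are three possibilities.
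\begin{itemize}
\item $Y_0$ is elliptic. The monodromy at $o$ is then a commutator, so it cannot be a reflection.
\item $Y_0$ is the $\la$-sphere. Then $k\vp$ is a polynomial in $\la$, and $\vp$ is bounded at infinity. So $\vp=1/k$, and the class is $1$.
\item After a rescaling, $Y_0$ is the sphere with coordinate $\zeta=e^{-\la}$.
\end{itemize}

\emph{Step 3: a hypergeometric equation.} In the last case, let $e^{2\pi i\alpha_1},\dots,e^{2\pi i\alpha_r}$, with $0\le\alpha_i<1$, be the eigenvalues of the monodromy at $\zeta=0$. Put $P(\nu)=\prod(\nu+\alpha_i)$. The elements $v\in V$ are bounded at $0$ and $\infty$, so $P(D)v=O(\zeta)$ at $0$. Choose a monic $Q(\nu)=\prod_{i=1}^r(\nu-\gamma_i)$ such that the odd series $\zeta^{-1}P(D)\vp-Q(D)\vp$ has no pole at $k=0$. By \eqref{pu}, all branches of this algebraic function are bounded everywhere. It is therefore constant, and so it is zero:
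\begin{equation}\label{hyp}
P(D)\vp=\zeta\,Q(D)\vp .
\end{equation}

The solution space of \eqref{hyp} is $V$. The $\gamma_i$ are its exponents at $\infty$, so $\gamma_i\ge0$. The exponent $-\frac12$ at $\zeta=1$ gives the Fuchs relation $\sum\alpha_i+\sum\gamma_i=r-\frac12$.

Let $\delta_0$ and $\delta_\infty$ be the multiplicities of the eigenvalue $1$ at $0$ and at $\infty$. By irreducibility the two monodromies have no common eigenvalue, and they have cyclic vectors \cite{BH}. As they have finite order, $\delta_0+\delta_\infty\le1$. By rationality, $\sum\alpha_i=(r-\delta_0)/2$, and the fractional parts of the $\gamma_i$ add up to $(r-\delta_\infty)/2$. Hence
\[
\sum\lfloor\gamma_i\rfloor=(\delta_0+\delta_\infty-1)/2 .
\]
So all $\gamma_i<1$ and $\delta_0+\delta_\infty=1$. Changing the sign of $\la$ if necessary, we assume that $\delta_\infty=1$.

Both characteristic polynomials are products of cyclotomic polynomials. Thus
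\begin{equation}\label{cyc}
\prod_i\frac{T-e^{2\pi i\alpha_i}}{T-e^{2\pi i\gamma_i}}=\frac{\prod_{i=1}^K(T^{a_i}-1)}{\prod_{j=1}^{K+1}(T^{b_j}-1)},\qquad\sum a_i=\sum b_j .
\end{equation}
The Laplace transform of \eqref{hyp} is $P(\nu)I(\nu)=Q(\nu+1)I(\nu+1)$, and this recursion determines $R$. It is also satisfied by $\prod\Gamma(a_i\nu+1)/\prod\Gamma(b_j\nu+1)$, up to an exponential factor. So the class is $\prod\Lambda(1/a_i)\prod\Lambda(-1/b_j)$.

The same recursion shows that the generating series of the ratios \eqref{ratio}, in a multiple of $1/\zeta$, solves \eqref{hyp}. Hence it is algebraic. By the theorem of Rodriguez-Villegas (\cite{RV}; see \cite[Sect.\,4]{Bo}), this series is algebraic if and only if all the ratios are integers.
\end{proof}

\subsection{The case $d=2$}

Consider the two families of equations
\begin{align}
&Dg=-4(g-e_1)(g-e_2)(g-e_3),\qquad \xi=1/g,\label{famA}\\
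&D\xi=\frac{\xi(x_2\xi^2+x_1)}{2(\xi^2-1)},\qquad g=\frac{\sqrt{x_1+x_2}}2\,\frac{\xi}{\xi^2-1},\qquad x_1+x_2\ne0 .\label{famB}
\end{align}
In each we take the solution with $g=1/2k+O(1)$.

\begin{lemma}\label{fam}
The classes with $\vp=g-\sigma g$ for \eqref{famA} are exactly those of type (A). The classes for \eqref{famB} are exactly those of type (B) with $x_1+x_2\ne0$, and the other classes of type (B) are of type (A). With $p=\xi(k)$, $q=\xi(-k)$, and $p',q'$ the same series in $k'$,
\begin{equation}\label{cross}
A=\frac{[p,p']\,[q,q']}{[p,q']\,[q,p']},\qquad [a,b]=a-b\ \text{ for \eqref{famA}},\qquad [a,b]=\frac{a-b}{a+b}\ \text{ for \eqref{famB}}.
\end{equation}
\end{lemma}
\begin{proof}
The series $I(\nu)$ is the saddle point expansion of $\int g\,e^{-\nu\la}d\la$ at $k=0$. A constant may be added to $g$ without changing it.

For \eqref{famA} put $x_i=4\prod_{j\ne i}(e_i-e_j)$. These values cover the cone $x_1x_2+x_2x_3+x_3x_1=0$. Up to a constant, $e^{-\nu\la}=\prod(g-e_i)^{\nu/x_i}$. After replacing $g$ by $g-e_3$, we recognize Euler's integral for $B(\nu/x_1,\nu/x_2)$. For \eqref{famB}, the variable $\xi^2$ gives in the same way $B(\nu/x_1+\frac12,\nu/x_2+\frac12)$. For $x_1,x_2>0$, the Stirling and duplication formulas now give the stated classes. The general case follows because the coefficients are rational in the parameters.

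Up to terms depending on one variable only, $\bD\log[\xi(k),\xi(k')]=-4g(k)g(k')$ in both cases. So the right side of \eqref{cross} satisfies \eqref{Aeq}, and it equals $1$ at $k'=0$.
\end{proof}

\begin{proposition}\label{typeAB}
If $d=2$, the class is of type (A) or (B), and there is no algebraic equation in two variables.
\end{proposition}
\begin{proof}
Let $Y$ be the curve of $\C(g,Dg)$. The series $g$ and $\sigma g$ are algebraically independent. Hence the difference of any two independent generic solutions of the equation for $g$ is a copy. Let $\eta\in\cC[[\la]]$ be the solution through a generic point of $Y$.

Apply Lemma \ref{rep} along $\{e\}\times Y$, for $e\in Y$. If $e$ is a pole of $d\la$, it shows that $g$ is finite at $e$. At any other point the Puiseux expansion $g_e$ of $g$ satisfies $g_e\in m_e\vp+\C[[\la]]$, by \eqref{pu} for $g_e-\eta$. So the zeros of $d\la$ are exactly the poles of $g$, and all of them are simple.

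We claim that an element $y\in\ac\vp$ of order one lies in $\ac g$ or in $\ac{\sigma g}$. Suppose not, and embed $\ac\vp$ by $(g,\sigma g)\mapsto(g,\eta)$. The image of $y$ is not in $\cP$, because $\eta$ is algebraic over $g$ and $y$. By \eqref{dich} it is fixed by $\sigma$. Then $\ac{g,\eta}=\ac{y,\eta}$ is stable under $\sigma$. So $\sigma g\in\ac{g,\eta}\cap\cP=\ac g$, a contradiction.

Let $e$ be a zero of $d\la$. Then $g_e-\sigma g_e=2m_e(g-\sigma g)$, so $g_e\in\ac\vp$. Changing the sign of the local parameter if necessary, we have $g_e\in\ac g$. Hence $g_e-2m_eg\in\ac g\cap\ac{\sigma g}=\C$. This gives an automorphism of $(Y,d\la)$ that takes the base point to $e$ and acts by $g\mapsto2m_eg+\mathrm{const}$.

The automorphism group of $(Y,d\la)$ is finite, since it permutes the zeros with stabilizers of order at most two. As $m_e$ is rational, $2m_e=\pm1$. Multiplier $1$ gives the identity, so there is at most one automorphism with multiplier $-1$. Thus $d\la$ has one or two zeros.

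If it has one zero, $g$ is a coordinate on $Y=\mathbb P^1$, and we obtain \eqref{famA}. If it has two, they are exchanged by an involution, whose fixed points must be poles of $d\la$. On the quotient, $d\la$ has a single simple zero. By the degree formula and the residue theorem, the quotient is rational and $d\la$ has at most three poles on it. So there are two fixed points and $Y=\mathbb P^1$. Normalize the involution to $\xi\mapsto-\xi$ and the zeros to $\pm1$, and shift $g$ to make it odd. This gives \eqref{famB}.

Now suppose that there is an equation in two variables, with frequency vector $f$. By Lemma \ref{dense}, $f(k)$ lies on a plane curve. This curve is not a line, since $f(0)=0$ and the components of $f$ are linearly independent. The field $\C(f)$ is stable under $\sigma$, and $p,q$ are algebraically independent. So both $p$ and $q$ are transcendental over $\C(f)$.

The equation holds for \eqref{soliton} and \eqref{cross} when the triples $(f,p,q)$ are arbitrary points of the Zariski closure of this arc, as long as the factors $A$ are finite. Take $M$ independent pairs of generic points, subject only to $q=p'$ within each pair. In each pair $f$ and $f'$ are independent, so $f+f'$ has algebraically independent components. The factor $A$ has a pole within each pair and is finite between different pairs. Approach this configuration with $a=a'\to0$ and $aa'A\to b_l$ in pair $l$. The limit is $1+\sum_lb_le^{(f_l+f_l')\cdot y}+O(b^2)$, which contradicts Lemma \ref{dense}.
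\end{proof}

Propositions \ref{rat}, \ref{d2}, \ref{typeC} and \ref{typeAB} prove (b)$\Rightarrow$(c) in both parts of Theorem \ref{thm}.

\section{Multi-point correlation functions}\label{s5}

From now on $\tau$ is the universal tau-function $\exp\sum_{n\ge2}\frac1{n!}\sum\Omega_{p_1\dots p_n}t_{p_1}\cdots t_{p_n}$ over $\cA$. The bilinear equations used below are polynomial in the Taylor coefficients of $\tau$. They are also invariant under multiplication by the exponential of an affine function. By Lemma \ref{sol}, it is therefore enough to verify them on solitons.

\subsection{Types (A) and (B)}

Define $\p/\p T_j=\sum_pc_{jp}\p_p$ by $\sum_pc_{jp}\theta_p(k)=\xi(k)^j-\xi(-k)^j$. Here $j\ge1$, and $j$ is odd in case \eqref{famB}. These frequencies span a dense subspace of the odd series, so the fields $\nabla(z)$ below have linearly independent coefficients. By \eqref{cross}, in the times $T$ the series \eqref{soliton} is the KP soliton with parameters $(p,q)$, or the BKP soliton with parameters $(p,-q)$ \cite{DJKM}. So $\tau$ is a KP or a BKP tau-function.

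For a KP tau-function with $\tau(0)=1$, Zhou's formula \cite{Z} is \eqref{main} with
\[
c=N=1,\qquad\nabla(z)=\sum_jz^{j-1}\frac{\p}{\p T_j},\qquad\Theta(z,z')=-\tau([z]-[z']),\qquad[z]=(z^j/j)_{j\ge1}.
\]
This settles type (A).

The square of a BKP tau-function is the restriction of a KP tau-function $\tau_{\rm KP}$ to $T_{\rm even}=0$ \cite{DJKM}. The coefficients of $\tau_{\rm KP}$ can be taken polynomial in those of $\tau$ \cite{WY}. Taking the even part of Zhou's formula in each $z_i$, we obtain \eqref{main} for type (B), with $c=\frac12$, $N=2$ and
\[
\nabla(z)=\sum_{j\ \rm odd}z^{j-1}\frac{\p}{\p T_j},\qquad\Theta(z,z')=-\frac12\Bigl((\epsilon z+\epsilon'z')\,\tau_{\rm KP}([\epsilon z]-[\epsilon'z'])\Bigr)_{\epsilon,\epsilon'=\pm1}.
\]

\subsection{Type (C): the root system}

The case $x=0$ is \eqref{bdy}, so let $x=1$. Define $\alpha_i\in(0,1)$ and $\gamma_i\in[0,1)$ by \eqref{cyc}, with common factors cancelled. By \eqref{lap}, $\vp$ satisfies \eqref{hyp}. The monodromy group on the solution space $V$ is irreducible and defined over $\Z$ \cite{BH}, and it is finite \cite{RV}.

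Normalize the invariant form by $(\vp,\vp)=2$. For $u\in V$, the function $u-\frac12(u,\vp)\vp$ is holomorphic at $\la=0$. The products $(\beta,\beta')$ of branches of $\vp$ are rational. Their squares are integers, as one sees from the trace of the product of two reflections. So the branches form a simply laced root system $\Delta$.

Let $h$ be the monodromy at $\zeta=0$, and $N$ its order. It has simple eigenvalues and no fixed vectors. The lattice $\Z\Delta$ is spanned by the $h^l\vp$. The form $L(u,v)=((1-h)^{-1}u,v)$ satisfies
\[
L(u,v)+L(v,u)=(u,v),\qquad L(hu,v)=L(u,v)-(u,v).
\]
Hence $L(\vp,\vp)=1$, and $L$ is integral on $\Z\Delta$.

Put $z=\zeta^{1/N}$ and $\omega=e^{2\pi i/N}$. Expand $u=\sum_{j\in J}u_jz^j$, so that $(hu)_j=\omega^ju_j$. For $j\in J$ the functional $u\mapsto u_j$ is nonzero, and $\vp_j\ne0$. Define $v_j^*$ by
\[
u_jv_j^*=-\frac1j\sum_{l=0}^{N-1}\omega^{-lj}(h^lu,v)\qquad(u\in V).
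\]
From now on $I(\mu)$ is the convergent integral $\int_0^\infty e^{-\mu\la}\vp\,d\la$.

\begin{lemma}\label{key}
We have $\vp_j^*=-4I(j/N)$.
\end{lemma}
\begin{proof}
Let $\mu=j/N$. By \eqref{hyp},
\[
\frac{u_{j+N}}{u_j}=\frac{Q(-\mu)}{P(-\mu-1)},\qquad \frac{I(\mu+1)}{I(\mu)}=\frac{P(\mu)}{Q(\mu+1)}.
\]
The $\alpha_i$, and the nonzero $\gamma_i$, are symmetric about $\frac12$. So the product of these two ratios is $\mu/(\mu+1)$, and $j\,u_jI(j/N)$ is $N$-periodic in $j$. We compute it as $j\to\infty$. We have $I(j/N)\sim\sqrt{\pi N/2j}$. The singularities of $u$ at $z=\omega^l$ give
\[
u_j=\frac{1}{2\sqrt{2\pi Nj}}\Bigl(\sum_l\omega^{-lj}(h^lu,\vp)+o(1)\Bigr).
\]
Hence $j\,u_jI(j/N)=\frac14\sum_l\omega^{-lj}(h^lu,\vp)$.
\end{proof}

Define
\[
f_j(v)=v_j^*z^{-j}+4N\sum_{i\in J}\frac{v_iz^i}{i+j},\qquad\text{so that}\qquad(D-j/N)f_j(v)=-4v .
\]
By Lemma \ref{key},
\begin{equation}\label{fj}
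f_j(\vp)=-4\int_0^\la e^{j(\la-\la')/N}\vp(\la')\,d\la'=-2\sum_p(j/N)^p\theta_p(k).
\end{equation}
This series is odd in $k$, whereas $f_j(v)$ is holomorphic at $\la=0$ if $v\perp\vp$. Thus $v\mapsto f_j(v)$ commutes with the monodromy at $\zeta=1$. It commutes with the monodromy at $\zeta=0$ by construction. Comparing \eqref{fj} with \eqref{Adef}, we also get
\begin{equation}\label{Az}
A(k,k')=\exp\sum_j\vp_jz^jf_j(\vp)(z')\qquad(\la>\la'>0).
\end{equation}

\subsection{Type (C): the bilinear equation}

On $\C[T_j:j\in J]$, graded by $\deg T_j=j$, consider for $\beta\in\Delta$ and $u\in V$ the fields
\[
E_\beta(z)=e^{\sum\beta_j^*z^{-j}T_j}e^{\sum\beta_jz^j\p/\p T_j},\qquad H_u(z)=D\sum_j\Bigl(u_j^*z^{-j}T_j+u_jz^j\frac\p{\p T_j}\Bigr).
\]
Let $\mathfrak g$ be the Lie algebra of $\Delta$, built with the $h$-invariant cocycle $(-1)^L$. Then $h$ lifts to an automorphism of $\mathfrak g$ of order $N$.

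We use the twisted vertex operator construction \cite{Le,BK}. For $h$ without fixed vectors, it realizes a level one module of the $h$-twisted affine algebra $\hat{\mathfrak g}$ on the tensor product of this Fock space with an irreducible module of a central extension of $\Z\Delta$. The commutator of that extension is $e^{2\pi iL}$, which is trivial in our case. So the Fock space itself is an irreducible level one module. On it $\hat{\mathfrak g}$ acts by the modes of the $H_u$ and of constant multiples of the $E_\beta$.

The constants are fixed, in the products that we need, by the operator product
\[
E_\beta(z)E_{-\beta}(z')\sim\frac1{\varrho_\beta^0(\la-\la')^2},\qquad\varrho_\beta^0=\frac1{N^2}\prod_{l=1}^{N-1}|1-\omega^l|^{(h^l\beta,\beta)}.
\]
Let $\{e_a\}$ be an orthonormal basis of $V$. Up to an additive constant, the split Casimir operator $\Xi$ is the constant term in $z$ of
\[
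\sum_{\beta\in\Delta}\varrho_\beta^0\,E_\beta(z)\otimes E_{-\beta}(z)-\frac12\sum_a:\!\bigl(H_{e_a}(z)\otimes1-1\otimes H_{e_a}(z)\bigr)^2\!:\,.
\]
It commutes with $\hat{\mathfrak g}$. The Kac--Wakimoto equation \cite{KW} says that $\Phi\otimes\Phi$ has the same eigenvalue as $1\otimes1$:
\begin{equation}\label{KW}
\Xi(\Phi\otimes\Phi)=\Bigl(\sum_\beta\varrho_\beta^0\Bigr)\,\Phi\otimes\Phi .
\end{equation}

\begin{proposition}\label{hir}
The series \eqref{Phi} satisfies \eqref{KW}.
\end{proposition}
\begin{proof}
We reduce the equation to regularity at a critical value, following an idea of Givental and Milanov \cite{GM}.

Let $G$ be the Gaussian factor in \eqref{Phi}. By \eqref{fj} and \eqref{Az}, for a soliton we have $\Phi=\prod_i(1+a_iE_\vp(z_i))\,G$, after a rescaling of the $a_i$ and analytic continuation in the $z_i$. The operator $1+aE_\vp(z)$ preserves \eqref{KW}. Indeed, $E_\vp(z)E_\vp(z')$ vanishes at $z'=z$, so $E_\vp\otimes E_\vp=\frac12(E_\vp\otimes1+1\otimes E_\vp)^2$ commutes with $\Xi$. It remains to treat $\Phi=G$.

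Put $f=\sum_j(T_j-T_j')f_j$ and $\varrho_\beta=\varrho_\beta^0\exp\bigl(4\int_\la^\infty\beta^2d\la\bigr)$. The difference of the two sides of \eqref{KW}, divided by $G\otimes G$, is the constant term at $\zeta=0$ of
\[
\mathcal T=\sum_{\beta\in\Delta}\varrho_\beta\bigl(e^{f(\beta)}-1\bigr)-\frac12\sum_a\bigl(Df(e_a)\bigr)^2 .
\]
We show that each Taylor coefficient of $\mathcal T$ in $T,T'$ is holomorphic on $\C^*$ and vanishes at $\zeta=\infty$. Its constant term at $0$ is then zero.

\emph{Monodromy.} At $\zeta=0$, $\mathcal T$ is clearly single-valued. At $\zeta=1$, $\varrho_\beta$ is holomorphic if $\beta\perp\vp$. By \eqref{Az},
\[
\varrho_{\pm\vp}=\lim_{\la'\to\la}\frac{A}{(\la-\la')^2}=\frac{1+O(\la)}{16\la^2},
\]
which is meromorphic in $\la$.

The other roots form pairs $\beta_\pm=v\pm\frac12\vp$ with $v\perp\vp$. As $D\log\varrho_\beta=-4\beta^2$, each $\varrho_{\beta_\pm}$ has a simple pole in $k$. For the same reason, continuation around $\la=0$ takes $\varrho_{\beta_+}$ to a multiple of $\varrho_{\beta_-}$. By Lemma \ref{key},
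\[
4\int_0^\infty v\vp\,d\la=-\sum_{l=1}^{N-1}(h^lv,\vp)\log(1-\omega^{-l}).
\]
We have $\arg(1-\omega^{-l})=\frac\pi2-\frac{\pi l}N$, $\sum_{l=0}^{N-1}h^l=0$ and $\sum_{l=0}^{N-1}l\,h^l=N(h-1)^{-1}$. Therefore
\[
\lim_{k\to0}\frac{\varrho_{\beta_+}}{\varrho_{\beta_-}}=\prod_{l=1}^{N-1}\Bigl(\frac{|1-\omega^l|}{1-\omega^{-l}}\Bigr)^{2(h^lv,\vp)}=e^{-2\pi iL(v,\vp)}=-1,
\]
because $L(v,\vp)=L(\beta_+,\vp)-\frac12$. So the multiple is $1$, and $\mathcal T$ is single-valued.

\emph{The point $\zeta=1$.} Write $f(\vp)=Ck+O(k^3)$. The roots $\pm\vp$ contribute $C^2/8\la+O(1)$ to $\mathcal T$. The last sum contributes $-C^2/8\la+O(1)$. All other terms are $O(1/k)$. Being single-valued, $\mathcal T$ is holomorphic at $\zeta=1$.

\emph{The point $\zeta=\infty$.} Let $\la\to-\infty$. Each $u\in V$ has a limit $u(\infty)$. From the differential equation for $f_j$ we get $f_j(u)\to4Nu(\infty)/j$ and $Df_j(u)\to0$. The functional $u\mapsto u(\infty)$ spans the invariants of the monodromy at $\infty$, so it is a multiple of a rational functional. It is nonzero on $\vp$, since otherwise it would be invariant under the whole group. The number $\vp(\infty)$ is purely imaginary, because $k$ is imaginary for $\la<0$. Hence $\beta(\infty)^2\le0$ for every root. If $\beta(\infty)\neq0$, then $\varrho_\beta\to0$. If $\beta(\infty)=0$, then $\varrho_\beta$ is bounded and $f(\beta)\to0$. So $\mathcal T\to0$.
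\end{proof}

This completes the proof of the bilinear equations in Theorem \ref{tau}.

\subsection{Type (C): the resolvent}

The algebra $\hat{\mathfrak g}$ is an affine Kac--Moody algebra, and its Chevalley generators can be chosen homogeneous \cite[Ch.\,8]{Kac}. The vector $1$ is a highest weight vector. Its weight $\varpi$ is fundamental, since the level is one. We extend $\varpi$ by zero on the root spaces. Let $\fp$ be the maximal parabolic subalgebra that stabilizes $\C\cdot1$. Let $\fn$ be the opposite nilradical, completed with respect to the degree.

\emph{Factorization.} We claim that $\Phi=\Psi\cdot1$ for some $\Psi\in\exp\fn$ with coefficients in $\cA$. The argument is that of \cite{PK}. Suppose that $\Phi=1+\Phi_e+\cdots$, where $\Phi_e$ is the lowest term of positive degree. Take the part of \eqref{KW} of degree $e$, and evaluate the first tensor factor at $T=0$. For each weight component $\Phi_\mu$ of $\Phi_e$ this gives
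\[
\bigl((\varpi,\varpi)-(\varpi,\mu)\bigr)\Phi_\mu\in\fn\cdot1 .
\]
The scalar is positive \cite[Prop.\,11.4]{Kac}. So $\Phi_e$ can be removed by an element of $\exp\fn$, and the claim follows by induction.

Apply this to the translates of $\Phi$, to get $\Phi(T+y)=\Phi(y)\,\Psi(y)\cdot1$. Write $H_\vp(z)=\sum_{j\in\Z}H_jz^j$ and $M_j=\Psi^{-1}H_j\Psi$. For $j>0$, $H_j$ is a multiple of $\p/\p T_j$. Let $\delta_j$ be the same multiple of $\p/\p y_j$. Differentiating the factorization gives $\Psi^{-1}\delta_j\Psi=(M_j)_\fn$ and $\delta_j\log\Phi=\varpi(M_j)$. Hence
\begin{equation}\label{lax}
\delta_iM_j=[M_j,(M_i)_\fn],\qquad\delta_i\delta_j\log\Phi=\varpi\bigl([M_j,(M_i)_\fn]\bigr).
\end{equation}

\emph{Matrices.} Modulo its centre, $\hat{\mathfrak g}$ is a free $\C[\zeta^{\pm1}]$-module of rank $\dim\mathfrak g$. With $B=\fn\cap\zeta\fp$ we have $\fn=B[[\zeta]]$ and $\fp=\zeta^{-1}B[\zeta^{-1}]$. The adjoint action represents the loop algebra by matrices $M=\sum M_{(l)}\zeta^l$ with $M_{(l)}\in\operatorname{End}B$. Elements of $\fp$ have no positive powers of $\zeta$. Elements of the opposite parabolic, in particular the $M_j$ with $j\le0$, have no negative powers.

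Since $\hat{\mathfrak g}$ is the universal central extension of the loop algebra, the nonzero cocycle $\sum_ll\Tr(M_{(-l)}M'_{(l)})$ has the form $\varpi'([M,M'])$ for some functional $\varpi'$. The cocycle vanishes on each of the two parabolics. So $\varpi'$ kills all root spaces, and all simple coroots killed by $\varpi$. Thus $\varpi=c\,\varpi'$ for some $c\neq0$, and
\begin{equation}\label{two}
\delta_i\delta_j\log\Phi=c\sum_{l>0}l\Tr\bigl(M_{j,(-l)}M_{i,(l)}\bigr).
\end{equation}

\emph{Generating series.} Define
\[
\Theta(z)=\sum_{j=1}^Nz^jM_j(z^N),\qquad\nabla(z)=-\zeta^{-1}\sum_{j>0}z^j\delta_j=-2\zeta^{-1}\sum_{p\ge0}(-D)^{p+1}\vp\;\p_p .
\]
The coefficients of $\nabla$ are linearly independent, because their poles at $k=0$ have different orders. From $M_{j+N}=\zeta^{-1}M_j$ we get
\[
\sum_{j\in\Z}z^jM_{j,(l)}=\zeta^{-l}\,\Theta(z).
\]

The matrices $M_j$ commute, and $(M_i)_\fp$ differs from the polar part of $M_i$ by a constant matrix. So summing the first equation of \eqref{lax} gives
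\begin{equation}\label{L1}
\nabla(z)\Theta(z')=\frac{[\Theta(z),\Theta(z')]}{\zeta-\zeta'}+[\mathcal Q(z),\Theta(z')]
\end{equation}
for some matrix $\mathcal Q(z)$.

The right side of \eqref{two} vanishes for $j\le0$. For $i\le0$ it equals $\varpi([M_j,M_i])=\varpi([H_j,H_i])$, which is a constant. We may therefore sum \eqref{two} over all integers $i,j$, at the cost of a term independent of $w$. The factor $G$ contributes another such term. We obtain
\begin{equation}\label{L2}
\nabla(z)\nabla(z')\log\tau=c\,\frac{\Tr\bigl(\Theta(z)\Theta(z')\bigr)}{(\zeta-\zeta')^2}+b(z,z').
\end{equation}

This is \eqref{main} for $n=2$. The induction of \cite[Sect.\,4.2]{BDY} now applies. Apply $\nabla(z_{n+1})$ to \eqref{main}, using \eqref{L1}. The terms with $\mathcal Q$ cancel, because the trace is invariant under conjugation. The remaining terms insert $\Theta(z_{n+1})$ between two neighbours $\Theta(z_a)$, $\Theta(z_b)$, with the factor
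\[
\frac1{\zeta_{n+1}-\zeta_b}-\frac1{\zeta_{n+1}-\zeta_a}=\frac{\zeta_a-\zeta_b}{(\zeta_a-\zeta_{n+1})(\zeta_{n+1}-\zeta_b)}.
\]
Each cyclic order on $n+1$ points arises exactly once, so \eqref{main} holds for $n+1$. At $y=0$ the coefficients of $\Theta$ lie in $\cA$. Theorems \ref{thm} and \ref{tau} are proved. \hfill$\Box$

\section{Further remarks}\label{s6}

For type (C), the matrix $\Theta$ is obtained from the tau-structure by a finite recursion in each order of $z$, and \eqref{lax} is a Lax representation with values in $\hat{\mathfrak g}$. We have not computed $\Theta$ in closed form for the topological solution. Doing so would give explicit series for the Hodge integrals of the 52 sporadic classes.

Our classification is limited to rank one. It does not cover the extended Toda hierarchy, or the Hurwitz Frobenius manifolds for which Hirota equations were recently obtained in \cite{Hur}. It would be interesting to carry the argument of Sect.\,\ref{s4} over to higher rank, where one expects the root system $\Delta$ to be replaced by the system of vanishing cycles.

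\end{document}
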